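\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Log-H\"older continuity of every order]{Log-H\"older continuity of every order for the integrated density of states of discrete random Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
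We prove that the integrated density of states of the Anderson model on $\Z^d$, $d\ge2$, is log-H\"older continuous of every order, both in the energy and in the single-site probability measure. The modulus of continuity is $\exp(-c(\log\log\frac1\eta)^2)$. The result holds at all energies and for every compactly supported single-site measure other than a point mass, so it covers the Bernoulli-Anderson model at any disorder. It improves the modulus $1/\log\frac1\eta$ of Craig and Simon, Hislop and Marx, and Shamis. An example shows that the constants must depend on a lower bound for the variance. The proof rests on a Harnack inequality for the Green function which holds with high probability.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction: The modulus of continuity of the integrated density of states}

How much can the integrated density of states of a random Schr\"odinger operator change when its single-site probability measure is perturbed? Hislop and Marx \cite{HM} bounded the change by $C/\log\frac1\eta$, where $\eta$ is the size of the perturbation. We show that in dimensions $d\ge2$, near any measure that is not a point mass, the change is smaller than every power of this quantity. The interesting case is that of a singular measure, such as a Bernoulli measure, for which the Wegner estimate gives no information.

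The operator under study is the Anderson Hamiltonian on $\ell^2(\Z^d)$,
\begin{equation}\label{eq:H}
(H\psi)(x)=(\Delta\psi)(x)+V_x\psi(x),\qquad (\Delta\psi)(x)=\sum_{y\sim x}\psi(y),
\end{equation}
where the $V_x$ are independent with common law $\mu$. Its \emph{density of states measure} (DOSm) is $n_\mu(f)=\E\langle\delta_0,f(H)\delta_0\rangle$, and its \emph{integrated density of states} (IDS) is $N_\mu(E)=n_\mu((-\infty,E))$.

\subsection{Summary of the results}

We work under two hypotheses.
\begin{description}
\item[{[H1]}] $H$ is given by \eqref{eq:H}, and $\mu$ belongs to the set $\mathcal P([-A,A])$ of probability measures on $[-A,A]$.
\item[{[H2]}] $d\ge2$, and the variance of $\mu$ is at least $\sigma^2>0$.
\end{description}
As in \cite{HM}, the weak-$^*$ topology on $\mathcal P([-A,A])$ is metrized by
\[
d_w(\mu,\nu)=\sup\{|\mu(f)-\nu(f)|:\ \|f\|_\infty+\mathrm{Lip}(f)\le1\}.
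\]

\begin{theorem}\label{thm:main}
Assume [H1]--[H2]. There are constants $C,c>0$, depending only on $d$, $A$ and $\sigma$, with the following properties.
\begin{itemize}
\item[(i)] For all $E\in\R$ and $0<\epsilon\le\frac13$,
\[
n_\mu([E-\epsilon,E+\epsilon])\le C\exp\big(-c(\log\log\tfrac1\epsilon)^2\big).
\]
\item[(ii)] For all $\nu\in\mathcal P([-A,A])$ with $0<\eta:=d_w(\mu,\nu)\le\frac13$,
\[
\sup_{E\in\R}|N_\mu(E)-N_\nu(E)|\le C\exp\big(-c(\log\log\tfrac1\eta)^2\big).
\]
\end{itemize}
In particular, the left sides are $O((\log\frac1\epsilon)^{-p})$ and $O((\log\frac1\eta)^{-p})$ for every $p>0$.
\end{theorem}

The bound of \cite{HM} is uniform over all of $\mathcal P([-A,A])$. No bound of the strength of Theorem \ref{thm:main} can be, as the next result shows.

\begin{prop}\label{prop:example}
Let $d\ge1$ and $A>2d+1$. There is $c>0$ such that, for every small $\eta>0$, some $\mu,\nu\in\mathcal P([-A,A])$ satisfy
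\[
d_w(\mu,\nu)\le\eta,\qquad \sup_E|N_\mu(E)-N_\nu(E)|\ge c\,(\log\tfrac1\eta)^{-d}.
\]
In particular, the uniform modulus $1/\log\frac1\eta$ is optimal for $d=1$.
\end{prop}

\begin{remark}
One expects H\"older continuity under [H1]--[H2], and we do not prove it. We also leave open the best power of the logarithm that holds uniformly over all measures when $d\ge2$; for $A>2d+1$ it lies between $1$ and $d$. Finally, \cite{HM} allows potentials that are constant on cubes, whereas we treat only the usual rank-one model.
\end{remark}

\subsection{Previous work on continuity and on unique continuation}

The main theorem of \cite{HM} consists of a H\"older estimate for the DOSm and the logarithmic estimate for the IDS. Shamis \cite{Sh} made the first of these optimal: for Lipschitz $f$,
\begin{equation}\label{eq:shamis}
|n_\mu(f)-n_\nu(f)|\le\mathrm{Lip}(f)\,W_1(\mu,\nu),
\end{equation}
where $W_1\le(A+1)d_w$ is the Kantorovich--Rubinstein distance. See \cite{HM2} for deterministic potentials. The modulus for the IDS remained $1/\log\frac1\eta$ in these papers. It comes from the theorem of Craig and Simon \cite{CS} on continuity in the energy, which holds for all bounded ergodic potentials and cannot be improved in that generality for $d=1$ \cite{GKr}. Bourgain and Klein \cite{BKl} gave a deterministic version.

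For independent potentials more is known in special situations. The IDS is at least as regular as $\mu$ \cite{CHK}. For $d=1$ it is H\"older continuous whenever $\mu$ is not a point mass \cite{CKM}, possibly with a small exponent \cite{ST}. For singular measures in higher dimensions, logarithmic moduli have been derived from multiscale analysis in regimes of localization. Germinet and Klein \cite{GK} treat continuum models near the bottom of the spectrum, and Imbrie \cite{Im} treats discrete measures with many atoms at large disorder. To our knowledge, no power of the logarithm above the first was known on the whole spectrum for a Bernoulli measure in any dimension $d\ge2$.

Bourgain and Kenig \cite{BKe} introduced unique continuation into the study of Bernoulli potentials. Lattice versions were found by Ding and Smart \cite{DS} for $d=2$ and by Li and Zhang \cite{LZ} for $d=3$. Liu, Shi and Zhang \cite{LSZ} obtained a probabilistic version for prescribed Cauchy data. The work closest to ours in method is that of Li, Liu and Zhang \cite{LLZ}, who prove localization near the spectral edge in every dimension. They show that with high probability every solution of controlled growth in a cube of side $R$ is not too small at $R^{d-o(1)}$ sites.

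We use several ideas from these papers. Lemma \ref{lem:fill} is a variant of the propagation lemma of \cite{LLZ}: the diagonal source--target geometry and the union bound over lists of cuts are theirs. Truncating the data on a sparsely occupied slice, as in Lemma \ref{lem:contact}, also appears in \cite{LLZ}. The cone property and the reduction to a recurrence on a simplex go back to \cite{LZ}. The use of sites whose influences have very different sizes is close in spirit to \cite{Im,LSZ}.

\subsection{Outline of the paper}

Section \ref{sec:anti} states a unique continuation estimate for combinations of two Green functions (Proposition \ref{prop:uc}). It asserts that such a function has comparable size on neighboring small cubes, and is of that size at almost all sites. We deduce that resampling the potential in a cube destroys a resonance there with probability close to one.

Section \ref{sec:ids} proves Theorem \ref{thm:main}. An absorbing potential on one small cube hardly changes the density of states in a much larger cube. In its presence, a resonant Green function must decay on the way to the absorber, and it can only do so gradually. It therefore takes widely separated sizes on many cubes. We show that the small probabilities attached to these cubes multiply, and that their product outweighs the number of ways to locate the cubes.

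The proof of Proposition \ref{prop:uc} occupies section \ref{sec:uc}. Appendix A proves a combinatorial selection lemma, and Appendix B proves Proposition \ref{prop:example}.

\section{Anti-concentration of the damped Green function}\label{sec:anti}

\subsection{Damped operators}

In sections \ref{sec:anti}--\ref{sec:uc} we assume [H1]--[H2] and fix $E$ with $|E|\le A+2d+1$. The constants $C,c>0$ depend only on $d,A,\sigma$ and may change from line to line. We write $|x|$ for the Euclidean norm, $\|x\|$ for the maximum norm, $B(x,r)=\{y\in\Z^d:\|y-x\|\le r\}$, and $\|\psi\|_B=\max_B|\psi|$. By [H2] there are constants $\gamma,q\in(0,1)$ such that
\begin{equation}\label{eq:nondeg}
\PP(|V_x-t|\le\gamma)\le q\qquad\text{for all }t\in\C.
\end{equation}

A \emph{damping} is a deterministic function $w:\Z^d\to(0,3]$ with $\inf w>0$. Given a damping, put
\[
L=H-E-iw,\qquad G=L^{-1}.
\]
Then $\|G\|\le1/\inf w$, $G(x,y)=G(y,x)$, and
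\begin{equation}\label{eq:ward}
\im G(x,x)=\sum_y w(y)|G(x,y)|^2 .
\end{equation}
All estimates below are uniform in $w$. For a finite set $P$ of \emph{sources}, let
\[
\cS_P=\{\psi\in\ell^2(\Z^d):\ L\psi=0\text{ on }\Z^d\setminus P\}.
\]
This space has dimension $|P|$ and does not depend on the potential on $P$. We measure the size of $\psi$ near $x$ by
\begin{equation}\label{eq:M}
M_\psi(x)=\max_{y\in\Z^d}|\psi(y)|e^{-|y-x|^2}.
\end{equation}
Throughout, $r$ is a sufficiently large integer and
\[
\ell=r^{16d}.
\]

\begin{prop}[Unique continuation]\label{prop:uc}
Let $p\in\Z^d$, and let $P$ consist of one or two of the sites $p+je_1$, $0\le j\le r$. With probability at least $1-\exp(-r^{1/11})$, the following hold for every $\psi\in\cS_P$ and every $x$ with $3\ell\le\|x-p\|\le\exp(r^{1/20})$:
\begin{itemize}
\item[(a)] $M_\psi(x)\le\|\psi\|_{B(x,r)}$, and $M_\psi(x')\ge e^{-3r}M_\psi(x)$ for all $x'\sim x$;
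\item[(b)] $M_\psi(x)\ge e^{-Cr\|x-p\|}\|\psi\|_{B(p,2r)}$;
\item[(c)] $|\psi(y)|\ge e^{-\ell^3}M_\psi(x)$ for all but a fraction $1/r$ of the sites $y\in B(x,\ell)$.
\end{itemize}
\end{prop}

We postpone the proof to section \ref{sec:uc} and turn to its main consequence.

\subsection{Resonant cubes}

Call $z\in\Z^d$ \emph{resonant} if $|G(y,y)|\ge e^{\ell^4}$ for at least half of the sites $y\in B(z,\ell)$.

\begin{prop}\label{prop:anti}
Let $\cG$ be the $\sigma$-algebra generated by the potential outside $B(z,4\ell)$. Outside an event in $\cG$ of probability at most $\exp(-r^{1/12})$,
\[
\PP(z\text{ is resonant}\mid\cG)\le Cr^{-1/2}.
\]
\end{prop}

\begin{proof}
1. Put $p=z+3\ell e_1$ and $p_i=p+ie_1$ for $1\le i\le r$. Let $V'$ be an independent copy of $V$. Let $V^i$ be $V$ with $V_{p_i}$ replaced by $V'_{p_i}$, and let $L^i,G^i$ be the corresponding operators. For $y\in B(z,\ell)$ the Schur complement formula gives $1/G^i(y,y)=V_y-\Sigma^i_y$, where $\Sigma^i_y$ depends on neither $V_y$ nor $V_{p_i}$. Define the event
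\[
A^i_y=\{|V_y'-\Sigma^i_y|\le e^{-\ell^4},\ |V_y-V_y'|>\gamma,\ |V_{p_i}-V'_{p_i}|>\gamma\}
\]
and let $n_y$ be the number of $i$ for which it occurs. Integrating first in $V_y$ and $V_{p_i}$, we obtain from \eqref{eq:nondeg}
\begin{equation}\label{eq:ny}
\E[n_y\mid\cG]\ge(1-q)^2\,r\,\PP\big(|G(y,y)|\ge e^{\ell^4}\mid\cG\big).
\end{equation}
On $A^i_y$ the number $G^i(y,y)$ is within $Ce^{-\ell^4}$ of $1/(V_y-V_y')$. Hence
\begin{equation}\label{eq:collide}
|G^j(y,y)-G^i(y,y)|\le Ce^{-\ell^4}\quad\text{on }A^i_y\cap A^j_y .
\end{equation}

2. Let $i\ne j$ and $P=\{p_i,p_j\}$. The space $\cS_P$ is the same for $V$, $V^i$ and $V^j$. The kernel $G^j-G^i$ is symmetric and its columns lie in this two-dimensional space. Since a binary quadratic form over $\C$ is a product of two linear forms, there are $\phi_1,\phi_2\in\cS_P$ with
\[
(G^j-G^i)(y,y')=\tfrac12\big(\phi_1(y)\phi_2(y')+\phi_2(y)\phi_1(y')\big).
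\]
Evaluate the identity $L^i(G^j-G^i)L^j=V^i-V^j$ at $(p_i,p_i)$. This gives
\[
|V_{p_i}-V'_{p_i}|\le C\|\phi_1\|_{B(p,2r)}\|\phi_2\|_{B(p,2r)}.
\]
Suppose that $|V_{p_i}-V'_{p_i}|>\gamma$ and that the conclusions of Proposition \ref{prop:uc} hold for $P$. By (b) and (c),
\[
|G^j(y,y)-G^i(y,y)|=|\phi_1(y)\phi_2(y)|\ge c\,e^{-2\ell^3-Cr\ell}
\]
for all but a fraction $2/r$ of the sites $y\in B(z,\ell)$. By \eqref{eq:collide}, $A^i_y\cap A^j_y$ can occur only for the remaining sites.

3. Let $\mathcal U$ be the event that the conclusions of Proposition \ref{prop:uc} hold for all pairs $\{p_i,p_j\}$. On $\mathcal U$, step 2 shows that the average of $n_y(n_y-1)$ over $B(z,\ell)$ is at most $2r$. The average of $n_y$ is then at most $2\sqrt r$. Since $n_y\le r$ always, averaging \eqref{eq:ny} over $y$ and using Markov's inequality yields
\[
\PP(z\text{ is resonant}\mid\cG)\le Cr^{-1/2}+C\,\PP(\mathcal U^c\mid\cG).
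\]
Finally, $\PP(\mathcal U^c\mid\cG)\le r^{-1/2}$ outside an event of probability at most $r^{5/2}\exp(-r^{1/11})$.
\end{proof}

\section{Quantitative continuity of the integrated density of states}\label{sec:ids}

Let $\epsilon>0$ be small. In this section we take
\begin{equation}\label{eq:param}
r=\lfloor(\log\tfrac1\epsilon)^{1/(100d)}\rfloor,\qquad R=\lfloor\exp(c_*\log^2r)\rfloor,\qquad w=\epsilon+1_{B(0,r)},
\end{equation}
where the small constant $c_*>0$ is chosen below. Note that $\ell^6\le\frac18\log\frac1\epsilon$ and $R\le\exp(r^{1/20})$. Theorem \ref{thm:main} will follow from a Wegner-type estimate in the presence of the absorbing cube $B(0,r)$.

\begin{prop}\label{prop:wegner}
If $20\ell\le\|b\|\le R$, then $\PP(|G(b,b)|\ge\epsilon^{-3/4})\le\exp(-r^{1/50})$.
\end{prop}

The proof needs the following way of selecting, from few candidates, points at which a slowly varying function takes separated values. It is proved in Appendix A.

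\begin{lemma}[Selection lemma]\label{lem:select}
Let $K\ge9$, $D\ge1$ and $T\le2^D$ be integers. There is a family $\mathfrak F$ of subsets of $\{1,\dots,T\}$ with these properties.
\begin{itemize}
\item[(i)] Every member has size between $\sqrt K/3$ and $K$, and at most $\exp(5m(1+2D/\log K))$ members have size $m$.
\item[(ii)] Let $h:\{1,\dots,T\}\to\R$ satisfy $h(1)<1$, $h(T)\ge K$ and $|h(t+1)-h(t)|<1$ for all $t<T$. Then some $\{t_1<\dots<t_m\}\in\mathfrak F$ satisfies $h(t_{j+1})\ge h(t_j)+1$ for $j<m$, and $h(t_m)<K$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:wegner}]
1. Let $T=\lfloor\|b\|/(10\ell)\rfloor$. For $1\le t\le T$ let $z_t$ be the point $(1-t/T)b$, rounded to $\Z^d$. The cubes $B(z_t,4\ell)$ are disjoint and do not contain $b$, and $z_T=0$. Consecutive points are joined by lattice paths of length at most $21d\ell$, whose distance from $b$ stays between $3\ell$ and $R$.

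Take $\mathfrak F$ from Lemma \ref{lem:select} with $K=\lfloor r^{1/20}\rfloor$ and $D=\lceil\log_2R\rceil$. We fix $c_*$ so small that $10D/\log K\le\frac14\log r$ for large $r$. Then $\mathfrak F$ has at most $e^{5m}r^{m/4}$ members of size $m$.

2. Suppose that $|G(b,b)|\ge\epsilon^{-3/4}$ and that the conclusions of Proposition \ref{prop:uc} hold for $p=b$, $P=\{b\}$. Put
\[
\psi=G(\cdot,b)/G(b,b),\qquad h(t)=-\ell^{-5}\log M_\psi(z_t).
\]
Since $\psi(b)=1$, property (b) gives $h(1)<1$. Property (a) gives $|h(t+1)-h(t)|<1$. By \eqref{eq:ward} we have $\sum w|\psi|^2\le\epsilon^{3/4}$, so $M_\psi(0)\le\|\psi\|_{B(0,r)}\le\epsilon^{3/8}$ and $h(T)\ge K$. Lemma \ref{lem:select} provides $\{t_1<\dots<t_m\}\in\mathfrak F$ such that the numbers $M_j=M_\psi(z_{t_j})$ satisfy
\begin{equation}\label{eq:lacunary}
M_{j+1}\le e^{-\ell^5}M_j,\qquad M_m\ge e^{-\ell^6}\ge\epsilon^{1/8}.
\end{equation}

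3. For any member $\{t_1<\dots<t_m\}$ of $\mathfrak F$ and $0\le j\le m$, let $U_j=\bigcup_{i>j}B(z_{t_i},4\ell)$. Let $V'$ be an independent copy of $V$. Let $L_j$ be the operator with damping $w_j=w+1_{U_j}$ whose potential is $V'$ on $U_j$ and $V$ elsewhere, and let $G_j=L_j^{-1}$. For $j\ge1$, denote by $\cE_j$ the event that $z_{t_j}$ is resonant for $G_j$.

We claim that all the $\cE_j$ occur for the member found in step 2. Indeed,
\[
f:=L_j\psi=\delta_b/G(b,b)+(V'-V-i)\psi1_{U_j}.
\]
By \eqref{eq:M} and \eqref{eq:lacunary}, $|\psi|\le e^{16d\ell^2-\ell^5}M_j$ on $U_j$. Also $\epsilon^{1/2}\le\epsilon^{1/4}M_j^2$. Therefore
\[
\sum_x\frac{|f(x)|^2}{w_j(x)}\le\epsilon^{1/2}+CK\ell^de^{32d\ell^2-2\ell^5}M_j^2\le e^{-\ell^5}M_j^2 .
\]
Since $\psi=G_jf$, the Cauchy--Schwarz inequality and \eqref{eq:ward} give
\[
|\psi(y)|^2\le e^{-\ell^5}M_j^2\,\im G_j(y,y).
\]
By property (c), $\im G_j(y,y)\ge e^{\ell^5-2\ell^3}\ge e^{\ell^4}$ for at least half of the sites $y\in B(z_{t_j},\ell)$. This proves the claim.

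4. Now fix a member of $\mathfrak F$. Let $\mathcal F_j$ be generated by $V'$ and by the values of $V$ outside $U_j$. These $\sigma$-algebras increase with $j$, and $\cE_j\in\mathcal F_j$. The potential of $L_j$ is i.i.d.\ with law $\mu$. For the event $\cE_j$, conditioning on $\mathcal F_{j-1}$ amounts to conditioning on this potential outside $B(z_{t_j},4\ell)$. So Proposition \ref{prop:anti} gives $\PP(\cE_j\mid\mathcal F_{j-1})\le Cr^{-1/2}$ outside an event in $\mathcal F_{j-1}$ of probability at most $\exp(-r^{1/12})$. Successive conditioning yields
\[
\PP(\cE_1\cap\dots\cap\cE_m)\le(Cr^{-1/2})^m+m\exp(-r^{1/12}).
\]
Summing over $\mathfrak F$, we bound the probability in the proposition by
\[
\exp(-r^{1/11})+\sum_{\sqrt K/3\le m\le K}e^{5m}r^{m/4}\Big((Cr^{-1/2})^m+m\exp(-r^{1/12})\Big).
\]
This is at most $\exp(-r^{1/50})$ for large $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
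For (i) we may assume that $|E|\le A+2d+1$, since otherwise the interval misses the spectrum. We may also assume that $\epsilon$ is small. Let $G^0=(H-E-i\epsilon)^{-1}$. The operator $\epsilon(G^0-G)$ has norm at most $2$ and rank at most $|B(0,r)|$. Hence
\[
\Big|\sum_{b\in B(0,R)}\epsilon\,(G^0-G)(b,b)\Big|\le2|B(0,r)|.
\]
By the spectral theorem and stationarity, $n_\mu([E-\epsilon,E+\epsilon])\le2\epsilon\,\E\im G^0(b,b)$ for every $b$. We average this over $b\in B(0,R)$. Using $\epsilon|G(b,b)|\le1$, and Proposition \ref{prop:wegner} when $\|b\|\ge20\ell$, we obtain
\[
n_\mu([E-\epsilon,E+\epsilon])\le C(\ell/R)^d+2\epsilon^{1/4}+2\exp(-r^{1/50}).
\]
By \eqref{eq:param}, each term is at most $C\exp(-c(\log\log\frac1\epsilon)^2)$.

For (ii), bound $1_{(-\infty,E)}$ from above and below by piecewise linear functions which pass from $1$ to $0$ over an interval of length $\sqrt\eta$. Then \eqref{eq:shamis} gives
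\[
|N_\mu(E)-N_\nu(E)|\le n_\mu([E-\sqrt\eta,E+\sqrt\eta])+(A+1)\sqrt\eta,
\]
and (i) completes the proof.
\end{proof}

\section{Proof of the unique continuation estimate}\label{sec:uc}

We use three classical facts.
\begin{itemize}
\item[(F1)] On $\R^k$, any $n$ real polynomials of degree at most two take at most $(Cn)^k$ sign vectors in $\{-,0,+\}^n$, with $C$ absolute \cite{Wa,PR}.
\item[(F2)] Let a function of $n$ independent variables change by at most $1$ when one variable is changed. Then it falls below its mean by $t$ or more with probability at most $e^{-2t^2/n}$ \cite{McD}.
\item[(F3)] Let $\xi_1,\dots,\xi_n$ be independent and real, with $\PP(|\xi_j-t|\le s)\le q$ for all $j$ and $t$. Then $\PP(|\sum\xi_j-t|\le s)\le C((1-q)n)^{-1/2}$ for all $t$ \cite{Ro}.
\end{itemize}

\subsection{Prescribed profiles are unlikely}

\begin{lemma}\label{lem:profile}
Let $|P|\le2$, and let $X\subset\Z^d\setminus P$ consist of $m$ pairwise non-adjacent sites. Let $F\subset\C^X$ be a deterministic subspace of dimension at most $f$. The probability that some $\psi\in\cS_P$ satisfies
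\begin{equation}\label{eq:profile}
\min_X|\psi|\ge1,\qquad\dist_{\ell^2(X)}(\psi|_X,F)\le1/m
\end{equation}
is at most $(Cm)^{2f+4}e^{-cm}$.
\end{lemma}

\begin{proof}
We may assume that $m$ is large. Let $L'$ be the restriction of $L$ to $\ell^2(\Z^d\setminus X)$. Let $J:\C^X\to\ell^2(\Z^d\setminus X)$ be given by $Ju=\Delta u$. The $m\times m$ matrix
\[
\cD=J^*(L')^{-1}J
\]
does not depend on $V|_X$, and $\im\cD\ge0$.

1. We first show that, with probability at least $1-e^{-cm}$, the matrix $\cD$ has at least $cm$ singular values bounded by a constant. For $\beta>0$ put $\tilde G=(L'-i\beta JJ^*)^{-1}$. The resolvent identity gives
\[
U:=(1-i\beta\cD)^{-1}=1+i\beta J^*\tilde GJ,\qquad\|U\|\le1 .
\]
Fix $x\in X$, let $Y$ be the set of its $2d$ neighbors, and condition on the potential outside $Y$. Then $\tilde G|_{Y\times Y}=(S+V|_Y)^{-1}$ with a fixed complex symmetric matrix $S$. The polynomial $\pi=\det(S+V|_Y)$ is affine in each variable $V_y$.

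For any $\alpha,\alpha'\in\C$, \eqref{eq:nondeg} shows that $|\alpha V_y+\alpha'|\ge c\max(|\alpha|,|\alpha'|)$ with probability at least $1-q$. By induction on the number of variables, with probability at least $(1-q)^{2d}$ the value $|\pi|$ is at least $c$ times the largest modulus of a coefficient of $\pi$. On this event the quantities
\[
\frac{\partial_y\pi}{\pi}=\tilde G(y,y),\qquad\frac{\partial_y\partial_{y'}\pi}{\pi}=\tilde G(y,y)\tilde G(y',y')-\tilde G(y,y')^2\quad(y\ne y')
\]
are bounded for $y,y'\in Y$. Hence $|(J^*\tilde GJ)(x,x)|\le C_1$, with a constant $C_1$ independent of $\beta$.

Choose $\beta=1/(2C_1)$. Then $|U(x,x)|\ge\frac12$ with probability at least $(1-q)^{2d}$, and so $\E\operatorname{Tr}U^*U\ge cm$. Since $\|U\|\le1$, the expected number of singular values of $U$ above a small constant is at least $cm$. Consequently, for a suitable constant $C_2$, the number $k$ of singular values of $\cD$ not exceeding $C_2$ has mean at least $cm$.

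This remains true conditionally on the potential outside the at most $2dm$ neighbors of $X$. Changing one $V_y$ changes $\cD$ by a matrix of rank at most one, and so changes $k$ by at most one. The assertion follows from (F2).

2. Condition on the potential outside $X$, and suppose that $k\ge cm$. There is a $k$-dimensional space $Z$ of row vectors $\zeta$ with $|\zeta\cD|\le C_2|\zeta|$. Choose $X_0\subset X$, $|X_0|=k$, so as to maximize the modulus of the $k\times k$ minor of a basis of $Z$. By Cramer's rule, for each $x\in X_0$ there is $\zeta^x\in Z$ whose restriction to $X_0$ is $\delta_x$ and whose entries have modulus at most one. Condition also on the potential on $X\setminus X_0$.

Let $\psi\in\cS_P$ satisfy \eqref{eq:profile}, and put $u=\psi|_X$ and $s=L\psi\in\C^P$. Eliminating the values of $\psi$ outside $X$ gives
\[
(V-E-iw)u=\cD u-J^*(L')^{-1}s .
\]
Choose $u_0\in F$ with $|u-u_0|\le1/m$ and apply $\zeta^x$. Since $|\zeta^x|\le\sqrt m$, we find
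\[
|V_xu_0(x)-b_x(u_0,s)|\le Cm^{-1/2}\qquad(x\in X_0),
\]
where the $b_x$ are linear functionals on $F\times\C^P$ determined by the conditioning. As $|u_0(x)|\ge\frac12$, the number $V_x$ is within $\gamma/4$ of $\re(b_x(u_0,s)/u_0(x))$.

3. Consider the quadratic polynomials
\[
\re\big(b_x(u_0,s)\overline{u_0(x)}\big)-t|u_0(x)|^2,\qquad x\in X_0,\quad t\in\tfrac\gamma4\Z\cap[-A-1,A+1],
\]
in at most $2f+4$ real variables. By (F1) they take at most $(Cm)^{2f+4}$ sign vectors. Each sign vector confines every $V_x$, $x\in X_0$, to an interval of length $\gamma$. By \eqref{eq:nondeg}, this has conditional probability at most $q^k\le e^{-cm}$.
\end{proof}

\subsection{A Harnack inequality}

If a solution is touched from above by a steep exponential, it obeys a recurrence that does not involve the potential. Lemma \ref{lem:profile} shows that this is unlikely.

\begin{lemma}\label{lem:contact}
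Let $n$ be a large integer, $\zeta\in\R^d$ with $\|\zeta\|\ge n^5$, $|P|\le2$, and $P\cap B(x_*,n+1)=\emptyset$. The probability that some $\psi\in\cS_P$ satisfies
\[
\psi(x_*)=1,\qquad|\psi(x_*+y)|\le e^{\zeta\cdot y+|y|^2}\quad\text{for all }y\in\Z^d
\]
is at most $e^{-c\sqrt n}$.
\end{lemma}

\begin{proof}
1. By the symmetries of the lattice we may assume that $x_*=0$ and $\zeta_1\ge\dots\ge\zeta_d\ge0$. For $0\le t\le n$ let
\[
\Pi_t=\{y\in\Z^d:\ y_1=-t,\ y_2,\dots,y_d\ge0,\ y_2+\dots+y_d=t\}.
\]
All these sites have the same parity, so no two are adjacent. They satisfy $\zeta\cdot y\le0$. Hence, for $y\in\Pi_t$, the values of $|\psi|$ at $y-e_1$ and at $y-e_1-e_i$, $1\le i\le d$, are at most $e^{-n^5+3n^2}$. The equation at $y-e_1$ gives
\begin{equation}\label{eq:rec}
\Big|\psi(y)+\sum_{i=2}^d\psi(y+e_i-e_1)\Big|\le e^{-n^4}\qquad(y\in\Pi_t,\ t<n).
\end{equation}
The sites $y+e_i-e_1$ in this sum belong to $\Pi_{t+1}$.

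2. Put $\theta_t=e^{-tn^2}$ and $I_t=\{y\in\Pi_t:|\psi(y)|\ge\theta_t\}$. We have $I_0=\{0\}$, and \eqref{eq:rec} shows inductively that no $I_t$ is empty. There is $1\le t\le n$ such that
\begin{equation}\label{eq:thin}
\sum_{s<t}|I_s|\ge\sqrt n\,|I_t| .
\end{equation}
Otherwise these sums would grow by a factor $1+n^{-1/2}$ at each step and would exceed $(2n+1)^d$.

Define $\hat\psi=\psi1_{I_t}$ on $\Pi_t$, and extend it to $\Pi_{t-1},\dots,\Pi_0$ by the exact recurrence $\hat\psi(y)=-\sum_{i\ge2}\hat\psi(y+e_i-e_1)$. By \eqref{eq:rec}, $|\psi-\hat\psi|\le2d^n\theta_t$ on these sets. Let
\[
X=\Big\{y\in\bigcup_{s<t}\Pi_s:\ |\hat\psi(y)|\ge\theta_{t-1}/2\Big\},\qquad f=|I_t|.
\]
The set $X$ contains $I_s$ for every $s<t$, so $m=|X|\ge\sqrt n\,f$ by \eqref{eq:thin}. Let $F$ consist of the restrictions to $X$ of all solutions of the exact recurrence whose data on $\Pi_t$ are supported in $I_t$. Then $\dim F\le f$, and $4\psi/\theta_{t-1}$ satisfies \eqref{eq:profile}.

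3. The space $F$ is determined by $(t,I_t,X)$. For given $f$ there are at most $n^{Cf}$ choices of $(t,I_t)$. Once these are fixed, $X$ is determined by the signs of the quadratic polynomials $|\hat\psi(y)|^2-\theta_{t-1}^2/4$ in the $2f$ real variables $\psi|_{I_t}$. These polynomials are deterministic, so by (F1) the set $X$ belongs to a deterministic list of at most $n^{Cf}$ sets. Lemma \ref{lem:profile} now bounds the probability in question by
\[
\sum_{f\ge1}n^{Cf}e^{-c\sqrt n\,f}\le e^{-c'\sqrt n}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:uc}, parts (a) and (b)]
Take $p=0$. We prove (a) and (b) in the larger range $C_0r\le\|x\|\le2\exp(r^{1/20})$, where $C_0$ is a large integer constant.

1. Let $\psi\in\cS_P$ be nonzero, and let the maximum defining $M_\psi(x)$ be attained at $x_*$. Then $\psi/\psi(x_*)$ satisfies the bound in Lemma \ref{lem:contact} with $\zeta=2(x_*-x)$. For $x_*\notin B(x,r)\cup B(0,2r)$ we apply that lemma with
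\[
n=\lfloor\min(\|x_*-x\|,\dist(x_*,P))^{1/5}\rfloor,
\]
distances being taken in the maximum norm. Sum the resulting probabilities over all such $x_*$ and over $\|x\|\le2\exp(r^{1/20})$. We find that, with probability at least $1-\exp(-cr^{1/10})$,
\begin{equation}\label{eq:where}
x_*\in B(x,r)\cup B(0,2r)
\end{equation}
for all these $x$, all nonzero $\psi\in\cS_P$ and all maximizers $x_*$. We work on this event. If $x_*\in B(x,r)$, then both inequalities in (a) follow from \eqref{eq:M}. It remains to exclude the other alternative and to prove (b).

2. Let $m_0=\|\psi\|_{B(0,2r)}>0$ be attained at $y$, and choose $e=\pm e_2$ with $e\cdot y\ge0$. Then $y+e\notin P$. The equation at $y+e$ provides $y'$ with
\[
|\psi(y')|\ge c|\psi(y)|,\qquad e\cdot y'\ge e\cdot y+1,\qquad\|y'-y\|\le2 .
\]
Iterating, we reach a site $x_1$ with $C_0r\le\|x_1\|\le C_0r+1$ and $|\psi(x_1)|\ge e^{-C_1C_0r}m_0$. Here and below, $C_1\ge1$ does not depend on $C_0$.

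3. Since $d\ge2$, any $x$ in our range can be joined to $x_1$ by a lattice path in that range, on which each site $x'$ is reached after at most $C_1\|x'\|$ steps. To obtain it, move first along the surface of $B(0,C_0r)$ and then outward. We proceed by induction along the path. If (a) holds at all sites before $x'$, then
\[
M_\psi(x')\ge e^{-C_1C_0r-3C_1r\|x'\|}m_0\ge e^{-4C_1r\|x'\|}m_0,
\]
which is (b) at $x'$. The sites of $B(0,2r)$ contribute at most $e^{-\|x'\|^2/4}m_0$ to the maximum defining $M_\psi(x')$. This is strictly smaller if $C_0>16C_1$. By \eqref{eq:where} the maximum is attained in $B(x',r)$, so (a) holds at $x'$.
\end{proof}

\subsection{Small values are rare}

Put $k=\lfloor\ell^{1/2}\rfloor$, $v_1=e_1-e_2$, and $v_i=e_1+e_i$ for $2\le i\le d$. Given $v\in\{v_1,\dots,v_d\}$ and $\tau>0$, call a site $y$ \emph{exceptional} for $\psi$ if $|\psi(y)|<\tau^3$, while $|\psi|\ge\tau$ at $\ell^{1/4}$ or more of the sites
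\[
y^{(j)}=y-e_1-jv,\qquad0\le j<k .
\]
The proof of the next lemma follows the cutting procedure of \cite{LLZ}, with (F3) as an additional input.

\begin{lemma}\label{lem:fill}
Fix $v$ and $0<\tau\le e^{-\ell^2}$, and let $\Lambda=B(x,2\ell)$. With probability at least $1-e^{-\ell}$, every $\psi$ with $L\psi=0$ on $\Lambda$ and $\|\psi\|_\Lambda\le1$ has at most $C\ell^{d-1/8}$ exceptional sites in $B(x,3\ell/2)$.
\end{lemma}

\begin{proof}
1. By symmetry let $v=e_1+e_2$. Put $\partial=\Lambda\setminus B(x,2\ell-2)$ and $f=|\partial|\le C\ell^{d-1}$. For $y\in\Lambda\setminus\partial$, the equation at $y-e_1$ expresses $\psi(y)$ through values at sites of $\Lambda$ with smaller first coordinate. This recursion defines random linear functionals $a_y$ on $\C^\partial$, of norm at most $e^{C\ell}$, such that $\psi(y)=a_y(\psi|_\partial)$ for every solution and every $y\in\Lambda$.

Write $\lambda(y)=y_1-y_2$. The recursion has the form
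\[
a_y=-a_{y-v}-V_{y-e_1}a_{y-e_1}+\cdots,
\]
where the omitted terms are deterministic multiples of functionals $a_z$ with $\lambda(z)<\lambda(y)$. By induction, $a_y$ depends only on the $V_z$ with $\lambda(z)\le\lambda(y)-2$ and on the $V_{y-e_1-jv}$ with $j\ge0$. Iterating $k$ times gives, for $y\in B(x,3\ell/2)$,
\begin{equation}\label{eq:linear}
a_y=a'-\sum_{j=0}^{k-1}(-1)^jV_{y^{(j)}}a_{y^{(j)}},
\end{equation}
where $a'$ and the $a_{y^{(j)}}$ do not depend on $V_{y^{(0)}},\dots,V_{y^{(k-1)}}$.

Fix a residue class modulo $k$, and call the sites $y\in B(x,3\ell/2)$ with $y_1$ in this class \emph{tests}. There are at most $C\ell^d/k$ of them. Order them by increasing $\lambda(y)$, then by increasing $y_1$, breaking ties arbitrarily. If a test $z$ precedes $y$, then $a_z$ and the $a_{z^{(j)}}$ do not depend on $V_{y^{(0)}},\dots,V_{y^{(k-1)}}$ either.

2. For a deterministic set $\cC$ of tests and a test $y$, define the Hermitian form
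\[
Q_y(u)=|u|^2+\tau^{-6}\sum_{z\in\cC,\ z\text{ precedes }y}|a_z(u)|^2,
\]
and let $\|a\|_y=\max\{|a(u)|:Q_y(u)=1\}$. Say that $y$ \emph{fails} for $\cC$ if $\|a_y\|_y<\tau^2$, while $\|a_{y^{(j)}}\|_y\ge\tau^{3/2}$ for at least $\ell^{1/4}$ indices $j<k$.

Condition on the whole potential except $V_{y^{(0)}},\dots,V_{y^{(k-1)}}$. This determines $Q_y$, the $a_{y^{(j)}}$, and which earlier tests fail. Suppose the second condition for failure holds. By averaging over the unit sphere of $Q_y$, we find $u$ on that sphere with $|\re a_{y^{(j)}}(u)|\ge\tau^{3/2}/(10\sqrt f)$ for at least $\ell^{1/4}/2$ indices. By \eqref{eq:linear}, \eqref{eq:nondeg} and (F3), the conditional probability that $|\re a_y(u)|<\tau^2$ is at most $C\ell^{-1/8}$. This bounds the conditional probability that $y$ fails.

The number $\Phi$ of failures therefore satisfies $\E\,2^{\Phi}\le\exp(C\ell^{d-1/8}/k)$. Hence $\Phi\le C\ell^{d-1/8}/k$ with probability at least $1-\exp(-\ell^{d-5/8})$. There are $k$ residue classes, and in each at most $\exp(C\ell^{d-1}\log\ell)$ sets $\cC$ with $|\cC|\le4f$. With probability at least $1-e^{-\ell}$, the bound on $\Phi$ holds for all of them. We work on this event.

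3. Given $\psi$ and a residue class, construct $\cC$ by running through the tests in order, adding $y$ whenever it is exceptional and $\|a_y\|_y\ge\tau^2$. Each addition multiplies the determinant of the form by $1+\tau^{-6}\|a_y\|_y^2\ge\tau^{-2}$. The determinant starts at $1$ and never exceeds $(C\ell^de^{C\ell}\tau^{-6})^f\le\tau^{-8f}$. Thus $|\cC|\le4f$.

Since $|\psi|<\tau^3$ on $\cC$, we have $Q_y(\psi|_\partial)\le5f$ for every test $y$. So $|\psi(y^{(j)})|\ge\tau$ implies $\|a_{y^{(j)}}\|_y\ge\tau/\sqrt{5f}\ge\tau^{3/2}$. It follows that every exceptional test either belongs to $\cC$ or fails for $\cC$. Summing over the residue classes, the number of exceptional sites is at most $k(4f+C\ell^{d-1/8}/k)\le C\ell^{d-1/8}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:uc}, part (c)]
Put $\tau_j=\exp(-3^j\cdot5d\ell^2)$. We work on the event used for (a) and (b), intersected with the events of Lemma \ref{lem:fill} for all $x$ under consideration, all $v_i$, and $\tau_0,\dots,\tau_d$. Its probability is at least $1-\exp(-r^{1/11})$.

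1. Let $\psi\in\cS_P$ be nonzero. Then $M_\psi(x)>0$, and by (a) we may normalize so that $\|\psi\|_\Lambda=1$, where $\Lambda=B(x,2\ell)$. We have $L\psi=0$ on $\Lambda$. By \eqref{eq:M} and (a), $e^{-4d\ell^2}\le M_\psi(x)\le1$. Since (a) was proved at every site of $\Lambda$,
\begin{equation}\label{eq:dense}
\|\psi\|_{B(x',r)}\ge M_\psi(x')\ge e^{-6dr\ell}M_\psi(x)\ge\tau_0\qquad(x'\in\Lambda).
\end{equation}

2. Let $g_j$ be the indicator function of $\{|\psi|\ge\tau_j\}$, and put
\[
(T_ig)(y)=\frac1k\sum_{n=0}^{k-1}g(y-e_1-nv_i),\qquad T=T_1\cdots T_d .
\]
On $B(x,3\ell/2)$ we have $g_{j+1}\ge T_ig_j-2\ell^{-1/4}-\chi_{ij}$, where $\chi_{ij}$ is the indicator function of the exceptional sites for $v_i$ and $\tau_j$. Apply this inequality $d$ times, then separately $d+1$ times, and use $g_{d+1}\ge g_d$. On $B(x,\ell)$ we obtain
\begin{equation}\label{eq:smooth}
2g_{d+1}\ge(T+T_1T)g_0-C\ell^{-1/4}-\chi,
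\end{equation}
where $\chi\ge0$ and $\sum_{B(x,\ell)}\chi\le C\ell^{d-1/8}$.

3. The vectors $v_i$ form a basis of the sublattice of even sites. The convolution kernel of $T$ equals $k^{-d}$ at the points $de_1+\sum n_iv_i$, $0\le n_i<k$. The kernel of $T_1T$ is at least $k^{-d}/2$ at the points $(d+1)e_1+\sum n_iv_i$ for which also $n_1\ge k/2$. These two families have opposite parities. Hence the kernel of $T+T_1T$ is at least $k^{-d}/2$ on a full cube of side $ck$. By \eqref{eq:dense}, $(T+T_1T)g_0\ge cr^{-d}$ on $B(x,\ell)$.

Since $\ell^{-1/4}=r^{-4d}$, \eqref{eq:smooth} shows that $g_{d+1}(y)=0$ forces $\chi(y)\ge cr^{-d}$. The number of such $y\in B(x,\ell)$ is at most
\[
Cr^d\ell^{d-1/8}=Cr^{-d}\ell^d\le|B(x,\ell)|/r .
\]
At all other sites of $B(x,\ell)$ we have $|\psi(y)|\ge\tau_{d+1}\ge e^{-\ell^3}M_\psi(x)$.
\end{proof}

\section{Appendix A: Proof of the selection lemma (Lemma \ref{lem:select})}

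Let $h$ be as in (ii). Extend it to $\{0,\dots,2^D\}$ by $h(0)=h(1)$ and $h(t)=h(T)$ for $t>T$. For each $n\in\{1,\dots,K\}$, bisect $[0,2^D]$ repeatedly. At an interval with midpoint $u$, pass to the left half if $n\le h(u)$ and to the right half otherwise. After $D$ steps we reach an interval $[s,s+1]$ with $h(s)<n\le h(s+1)$. Since the increments of $h$ are less than one, different $n$ end in different intervals.

The intervals visited form a binary tree. If $n_j$ is its number of nodes at depth $j$, then $n_0=1$ and $n_D=K$. The integers passing through a given node are consecutive. At a branching node with midpoint $u$, the largest integer sent to the left is $\lfloor h(u)\rfloor$, and the smallest sent to the right is $\lfloor h(u)\rfloor+1$. Hence $1\le h(u)<K$, so that $1<u<T$. Moreover, $\lfloor h(u)\rfloor$ is strictly increasing in $u$ as $u$ ranges over the midpoints of the branching nodes.

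Choose $k$ maximizing $n_kK^{-k/(2D)}$. Comparison with depth $D$ gives $n_k\ge\sqrt K$. Comparison with the depths $j\le k$ gives
\[
\sum_{j\le k}n_j\le\frac{n_k}{1-K^{-1/(2D)}}\le n_k\Big(1+\frac{2D}{\log K}\Big).
\]
The tree truncated at depth $k$ has $n_k-1$ branching nodes. List their midpoints in increasing order and keep the first, the third, and so on. This gives $m=\lfloor n_k/2\rfloor\ge n_k/3$ points with the properties in (ii).

Let $\mathfrak F$ be the family of all sets obtained in this way as $h$ varies. A member of size $m$ is determined by a rooted subtree of the binary tree with at most $s=3m(1+2D/\log K)$ nodes. There are at most $4^s$ such subtrees, which proves (i). \qed

\section{Appendix B: Nearly degenerate measures (Proposition \ref{prop:example})}

We use a trial function argument of the kind found in \cite{ST}. Let $\lambda=2d+1$. The operator $\Delta+\lambda1_{\{0\}}$ has an eigenvalue $E_0\ge\lambda$. This lies outside its essential spectrum $[-2d,2d]$, so the normalized eigenfunction $\phi$ decays exponentially.

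For a large integer $n$ let $\mu=(1-n^{-d})\delta_0+n^{-d}\delta_\lambda$, and partition $\Z^d$ into cubes of side $n$. Call a cube good if it contains exactly one site with $V_x=\lambda$, and this site is at distance at least $n/4$ from the complement of the cube. A cube is good with probability at least $c>0$.

In each good cube, translate $\phi$ to that site and truncate it at distance $n/8$. The resulting function $\psi$ satisfies $\|(H-E_0)\psi\|\le\epsilon\|\psi\|$ with $\epsilon=Ce^{-cn}$. Both $\psi$ and $H\psi$ are supported in the cube, so the same inequality holds on the span of all these functions. Counting eigenvalues in large boxes, we obtain
\[
n_\mu([E_0-\epsilon,E_0+\epsilon])\ge cn^{-d}.
\]

Let $\nu$ be the translate of $\mu$ by $3\epsilon$. For large $n$ it belongs to $\mathcal P([-A,A])$. We have $d_w(\mu,\nu)\le3\epsilon$ and
\[
N_\mu(E_0+2\epsilon)-N_\nu(E_0+2\epsilon)=n_\mu([E_0-\epsilon,E_0+2\epsilon))\ge cn^{-d}.
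\]
It remains to take the smallest $n$ for which $3\epsilon\le\eta$; then $n\le C\log\frac1\eta$. \qed

\end{document}
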